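\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{introtheo}{Theorem}
\renewcommand{\theintrotheo}{\Alph{introtheo}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\Q{{\bf Q}}
\def\Z{{\bf Z}}
\def\F{{\bf F}}
\def\Qp{{\Q_p}}
\def\Zp{{\Z_p}}
\def\Fp{{\F_p}}
\def\G{{\mathcal G}}
\def\p{{\mathfrak p}}
\def\Gal{{\mathrm{Gal}}}
\def\sep{{\mathrm{sep}}}
\def\rd{{\mathrm{rd}}}

\title{Golod--Shafarevich groups and wild ramification of bounded depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field. A Galois extension of $K$ is arithmetically profinite if all of its upper ramification groups are open, and Fesenko has asked whether a finitely generated free pro-$p$ group can be the Galois group of such an extension. In this paper, we use overconvergent $\varphi$-modules with non-commutative coefficients to show that this is impossible in rank at least $2$, and more generally for every Golod--Shafarevich group. We also determine when the Galois groups with ramification of bounded depth of Hajir and Maire are infinite for large depth, if all the primes above $p$ are allowed to ramify. As an application, every number field which is not totally real has, for every $p$, an infinite pro-$p$ extension which is unramified outside $p$ and has bounded root discriminant.
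\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $p$ be a prime number and let $K$ be a local field with finite residue field of characteristic $p$. The group $G$ of a Galois extension $L/K$ carries the upper ramification filtration $(G^u)_{u\geq 0}$. The extension is said to be arithmetically profinite (APF) if every $G^u$ is open, which is the condition under which Fontaine and Wintenberger attach to it a field of norms \cite{Win83}. At the other extreme, it has bounded depth if $G^u$ is trivial for $u$ large enough. Thus $L/K$ is APF exactly when it has no infinite Galois subextension of bounded depth.

When $K$ is a finite extension of $\Qp$, Sen has shown in \cite{Sen72} that every totally ramified $p$-adic Lie extension of $K$ is APF, and much less is known about other groups. In \cite{Fes99}, Fesenko constructed APF extensions of $p$-adic fields whose groups are not analytic, and proved that in characteristic $p$ there is no restriction at all: every countably based pro-$p$ group is the group of an APF extension of $\Fp(\!(X)\!)$. He then asked \cite[\S 5, Problem]{Fes99} whether, given a finitely generated free pro-$p$ group, there exist a finite extension $K$ of $\Qp$ and an APF extension of $K$ with this group (see also \cite{Sau01}). A positive answer would realize all finitely generated pro-$p$ groups in characteristic $0$.

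The first goal of this paper is to show that the answer is negative. The obstruction applies to all Golod--Shafarevich groups (definition \ref{defi GS}), a class which contains the non-abelian free pro-$p$ groups of finite rank, and the pro-$p$ groups whose minimal numbers of generators and relations satisfy $d\geq 2$ and $r<d^2/4$.

\begin{introtheo}\label{theo A}
Let $K$ be a finite extension of $\Qp$ and let $L/K$ be a Galois extension with group $G$. Assume that an open subgroup of $G$ has a Golod--Shafarevich quotient. Then for $u$ large enough, the group $G/G^u$ is infinite and is not $p$-adic analytic, so that $L/K$ is not APF.

In particular, a free pro-$p$ group is the Galois group of an APF extension of a $p$-adic field if and only if its rank is at most $1$.
\end{introtheo}

Over number fields, extensions of bounded depth are of interest because their root discriminants are bounded. Let $F$ be a number field of signature $(r_1,r_2)$, let $S$ be a finite set of finite primes of $F$, and let $G_S$ be the group of the maximal pro-$p$ extension $F_S/F$ unramified outside $S$. Given real numbers $\nu=(\nu_\p)_{\p\in S}$, all at least $1$, Hajir and Maire have introduced in \cite{HM02} the quotient $G_{S,\nu}$ of $G_S$ by the ramification groups of index $\nu_\p$ at the primes $\p\in S$. These groups share many properties with the groups of tame extensions. The main difficulty, as explained in \cite{HM02}, is that no estimate was available for their number of relations, so that the Golod--Shafarevich inequality could not be applied to them.

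Hajir, Maire and Ramakrishna later found infinite quotients of $G_S$ of bounded depth by forcing the decomposition groups above $p$ to be finite (\cite{HMR21}, \cite{HMR20}). This works for example if $F/\Q$ is Galois and totally imaginary, contains $\mu_p$ and has at least $8$ primes above $p$. The resulting towers are unramified above a finite level, so this method cannot apply when $F_S/F$ is totally ramified at a prime, as it is for $F=\Q(i)$, $p=2$ and $S=\{1+i\}$. Our second result needs no assumption on the decomposition of $p$. We let $\delta_S=\sum_{\p\in S,\,\p\mid p}[F_\p:\Qp]$.

\begin{introtheo}\label{theo B}
Let $F$ be a number field and let $S$ be a finite set of finite primes of $F$.
\begin{enumerate}
\item If an open subgroup of $G_S$ has a Golod--Shafarevich quotient, then $G_{S,\nu}$ is infinite, and is not $p$-adic analytic, for $\nu$ large enough.
\item If $\delta_S>r_1+r_2$, then $G_{S,\nu}$ is infinite for $\nu$ large enough.
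\item If $\delta_S=r_1+r_2$, then $G_{S,\nu}$ is infinite for some $\nu$ if and only if $G_S$ is not $p$-adic analytic.
\end{enumerate}
\end{introtheo}

If $S$ contains all the primes above $p$, then $\delta_S=r_1+2r_2$, and items $2$ and $3$ cover every case. In particular, \emph{a number field which is not totally real has, for every $p$, an infinite pro-$p$ extension which is unramified outside $p$ and has bounded root discriminant}.

In order to prove these theorems, we do not count relations in the group. As in Golod's construction of infinite torsion groups \cite{Gol64}, we impose infinitely many relations on the group algebra, and we take the image of the group in the quotient. The point is that the depth of ramification can be bounded by relations which all have large degree, with a bounded number of them in each degree. The filtered algebras below are defined in \S\ref{subsec filtered}, the main example being the completed group algebra of a finitely generated pro-$p$ group, and we let $\kappa(x)=\min_{s\in\Z,\,s\geq 0}(s+xp^{-s})$.

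\begin{introtheo}\label{theo C}
Let $K$ be an extension of $\Qp$ of degree $n$ and ramification index $e$, with absolute Galois group $\G_K$. Let $(Q,(Q_m)_{m\geq 0})$ be a filtered $\Fp$-algebra, let $\rho:\G_K\to 1+Q_1$ be a continuous homomorphism, and let $N\geq 1$ be an integer. Then there exist:
\begin{enumerate}
\item for each $m>N$, a subset $R_m$ of $Q_m$ with at most $6n$ elements;
\item a subset $R'$ of $Q_{4N+1}$ with at most $3$ elements;
\end{enumerate}
such that, modulo the closed two-sided ideal generated by $R'$ and the $R_m$, the homomorphism $\rho$ is trivial on $\G_K^u$ for $u=e\,\kappa(12N+1)$.
\end{introtheo}

These relations come from $p$-adic Hodge theory. The restriction of $\rho$ to a Kummer extension of $K$ is described by a $\varphi$-module of rank $1$, that is by a Laurent series $A$ in one variable $T$ whose coefficients lie in $Q\otimes k$, where $k$ is the residue field of $K$. We show that $A$ can be chosen overconvergent, in the sense that the coefficients of $T^{-j}$ in $A$ and in $A^{-1}$ have degree at least $j/3e$. Setting these coefficients equal to zero for all large $j$ gives a $\varphi$-module of finite height, and finite height implies bounded depth.

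The two steps have well known models. Bounds for the ramification in terms of the height go back to Fontaine \cite{Fon85}, and were obtained for Kummer extensions by Caruso and Liu \cite{CL11} and by Caruso \cite[Th\'eor\`eme 2]{Car13}. We prove the version that we need by a method of Abrashkin (\cite{Abr98}, \cite{Abr15}). With commutative coefficients of characteristic $0$, overconvergence is due to Cherbonnier and Colmez \cite{CC98} and to Berger and Colmez \cite{BC08} for the cyclotomic extension. For Kummer extensions it is due to Gao and Liu \cite{GL20}, to Gao and Poyeton \cite{GP21}, and in families to Karnataki and Poyeton \cite{KP21}. The last two papers transfer overconvergence from the cyclotomic extension to the Kummer extension by means of locally analytic vectors. We also start from a Galois tower, but our coefficients are non-commutative and of characteristic $p$, and the transfer is made through the ramification filtration.

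Since theorem \ref{theo C} is explicit, it gives uniform bounds for the root discriminant $\rd_M=|\mathrm{disc}_M|^{1/[M:\Q]}$.

\begin{introtheo}\label{theo D}
Let $F$ be a totally imaginary number field and let $p$ be any prime. There is an infinite pro-$p$ extension of $F$, unramified outside $p$, whose finite subextensions $M/F$ all satisfy
$$\rd_M\leq p^{1+\kappa(109)}\cdot\rd_F\leq p^{2+109/p}\cdot\rd_F.$$
There is also an infinite pro-$2$ extension of $\Q$, unramified outside $\{2,\infty\}$, whose finite subextensions all have root discriminant less than $590$.
\end{introtheo}

The factor $p^{2+109/p}$ is asymptotically optimal as $p\to\infty$ (proposition \ref{prop lower bound}). We have not tried to optimize the numbers $109$ and $590$.

\subsection*{Organization of the paper}
Section 1 collects the facts on ramification groups and fields of norms that we use, and introduces two towers with the same Herbrand function. In section 2, we attach $\varphi$-modules to representations with values in a filtered algebra, and we relate their poles to ramification. Section 3 proves overconvergence over the first tower, which is a $\Zp$-extension, and deduces a ramification bound over $K$. In section 4, we use this bound to get overconvergence over the Kummer tower, and we prove theorem \ref{theo C}. Theorems \ref{theo A} and \ref{theo B} are proven in section 5, and the last section contains the computations which give theorem \ref{theo D}.

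\section{Ramification groups and fields of norms}

\subsection{Ramification groups and first definitions}
All our local fields have a finite residue field of characteristic $p$, and a $p$-adic field is a finite extension of $\Qp$. If $K$ is a local field, we let $v_K$ be its normalized valuation, extended to a separable closure $K^\sep$. We let $\G_K=\Gal(K^\sep/K)$, and we let $\G_K^u$ be the upper ramification groups, numbered as in \cite[Ch. IV]{Ser79}.

\begin{defi}
Let $u\geq 0$. A continuous homomorphism $\rho$ from $\G_K$ to a profinite group has depth at most $u$ if $\rho(\G_K^{u'})=1$ for all $u'>u$.
\end{defi}

If $\rho$ has finite image and does not have depth at most $u$, then there is a largest $u'>u$ such that $\rho(\G_K^{u'})\neq 1$, which we call the largest break of $\rho$.

A separable extension $L/K$ is APF if $\G_K^u\G_L$ is open in $\G_K$ for all $u$, and its Herbrand function is then
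$$\psi_{L/K}(u)=\int_0^u[\G_K^0:(\G_K^0\cap\G_L)\G_K^x]\,dx.$$
Recall (see \cite[\S 1]{Win83} and the appendix of \cite{Del84}) that if $K'/K$ is finite and separable, then
\begin{equation}\label{eq subgroup}
\G_K^u\cap\G_{K'}=\G_{K'}^{\psi_{K'/K}(u)}.
\end{equation}
We have $\G_K^u\subset\G_{K'}$ for all $u>b$ if the slope of $\psi_{K'/K}$ on $]b,+\infty[$ is the ramification index $e(K'/K)$. In particular, if $K'/K$ is tamely ramified, then $\G_K^u=\G_{K'}^{e(K'/K)u}$ for $u>0$. If $K'/K$ is totally ramified and $\varpi$ is a uniformizer of $K'$, then
\begin{equation}\label{eq herbrand}
\psi_{K'/K}^{-1}(x)=\frac{1}{[K':K]}\sum_{\sigma}\min\bigl(x,v_{K'}(\sigma(\varpi)/\varpi-1)\bigr),
\end{equation}
where $\sigma$ runs through the $K$-embeddings of $K'$ in $K^\sep$.

\begin{prop}\label{prop norms}
Let $K$ be a $p$-adic field with residue field $k$, let $K_\infty/K$ be an infinite totally ramified APF extension, and let $E=X_K(K_\infty)\simeq k(\!(T)\!)$ be its field of norms.
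\begin{enumerate}
\item The functor $L\mapsto X_K(L)$ identifies the finite extensions of $K_\infty$ with the finite separable extensions of $E$. Under the resulting isomorphism $\G_E=\G_{K_\infty}$, we have
$$\G_E^{\psi_{K_\infty/K}(u)}=\G_K^u\cap\G_{K_\infty}.$$
\item If $K_\infty/K$ is Galois, the action of $\G_E$ on $E^\sep$ extends to $\G_K$. Let $L$ be a finite extension of $K_\infty$ which is Galois over $K$, and let $\varpi$ be a uniformizer of $M=X_K(L)$. Then $\G_K$ acts continuously on $M$ through $\Gal(L/K)$, and $\psi_{L/K}=\psi_{M/E}\circ\psi_{K_\infty/K}$. For $u>0$, an element $\sigma$ of the inertia group belongs to $\Gal(L/K)^u$ if and only if $v_M(\sigma(\varpi)/\varpi-1)\geq\psi_{L/K}(u)$.
\end{enumerate}
\end{prop}
\begin{proof}
See \cite[\S\S 3.1--3.3]{Win83}.
\end{proof}

If $\sigma$ is in the inertia group and $v_M(\sigma(\varpi)/\varpi-1)=i>0$, then expanding in powers of $\varpi$ shows that, for $y\in M$,
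\begin{equation}\label{eq gain}
v_M(\sigma(y)-y)\geq v_M(y)+i,\quad\text{with equality if } p\nmid v_M(y).
\end{equation}

Let now $E=k(\!(T)\!)$ and $v=v_E$. We say that $\alpha\in E$ is reduced if $v(\alpha)\geq 0$ or if $v(\alpha)$ is prime to $p$.

\begin{lemm}\label{lemm AS}
\begin{enumerate}
\item For every $\alpha\in E$, there exists $x\in E$ such that $\alpha+x^p-x$ is reduced.
\item Assume that $\alpha\in E$ is reduced and that $y^p-y=\alpha$. If the character $g\mapsto g(y)-y$ of $\G_E$ has depth at most $u$, then $v(\alpha)\geq -u$.
\item If $y\in E^\sep$ and $v(y^p-y)\geq -r$ with $r\geq 0$, then $v(y^p)\geq -r$. If $y\in E$ and $v(y^p-y)<0$, then $p$ divides $v(y^p-y)$.
\end{enumerate}
\end{lemm}
\begin{proof}
The first two items are the usual ramification theory of Artin--Schreier extensions \cite[Ch. III, \S 2]{FV02}. The last one follows from the fact that $v(y^p-y)=pv(y)$ if $v(y)<0$.
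\end{proof}

\subsection{Two towers with the same Herbrand function}
The function $\kappa(x)=\min_{s\geq 0}(s+xp^{-s})$ is an increasing, piecewise linear bijection of $[0,+\infty[$. Its vertices are the points $(\frac{p^j}{p-1},j+\frac{1}{p-1})$ for $j\geq 1$. Let $K$ be a $p$-adic field with ramification index $e$. The two towers that we use both satisfy
\begin{equation}\label{eq tower}
\psi_{K_\infty/K}(e\kappa(x))=ex\quad\text{for all } x\geq 0.
\end{equation}

\begin{lemm}\label{lemm Kummer}
Let $\pi_0$ be a uniformizer of $K$, let $\pi_{j+1}^p=\pi_j$ for $j\geq 0$, and let $K_\infty=\bigcup_jK(\pi_j)$. Then $K_\infty/K$ is totally ramified and APF, and it satisfies \eqref{eq tower}.
\end{lemm}
\begin{proof}
By \eqref{eq herbrand}, the inverse of the Herbrand function of $K(\pi_j)/K$ is
$$p^{-j}\sum_{\zeta\in\mu_{p^j}}\min\bigl(x,p^jv_K(\zeta-1)\bigr)=\min_{0\leq s\leq j}(se+xp^{-s}).$$
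On each bounded interval, this is equal to $e\kappa(x/e)$ for $j$ large enough.
\end{proof}

\begin{lemm}\label{lemm Zp}
After replacing $K$ by a finite tamely ramified extension, the number $C=pe/(p-1)$ is an integer divisible by $p$, and there exists a totally ramified extension $K_\infty/K$ with Galois group $\Gamma\simeq\Zp$, satisfying \eqref{eq tower} and such that:
\begin{enumerate}
\item for every $u>0$, we have $\Gamma^u=\{g^{p^j}:g\in\Gamma\}$ for an integer $j\geq 0$ such that $Cp^j\geq\psi_{K_\infty/K}(u)$;
\item if $\gamma$ generates $\Gamma$ and $T$ is a uniformizer of $E=X_K(K_\infty)$, then $v_E(\gamma(T)/T-1)=C$.
\end{enumerate}
\end{lemm}
\begin{proof}
We replace $K$ by the maximal unramified extension of $K(\mu_p)$ inside $K(\mu_{p^\infty})$. Then $\mu_p\subset K$, so that $p-1$ divides $e$, and $K(\mu_{p^\infty})/K$ is totally ramified. Let $U^i$ be the unit filtration of $K$. Recall from \cite[Ch. I, \S 5 and Ch. III, \S 2]{FV02} that $(U^i)^p=U^{i+e}$ for $i>e/(p-1)$, and that there exists $\omega\in U^C$ such that $K(\omega^{1/p})$ is the unramified extension of degree $p$.

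If $\zeta\in\mu_{p^\infty}(K)$, then $K(\zeta^{1/p})/K$ is trivial or ramified. Therefore $\omega$ is not a $p$-th power in the free $\Zp$-module $U^1/\mu_{p^\infty}(K)$, and there exists a continuous homomorphism $\chi:U^1\to\Zp$ such that $\chi(\omega)=1$. We extend $\chi$ to $K^\times$ by making it trivial on a uniformizer and on the roots of unity of order prime to $p$, and we let $K_\infty/K$ be the corresponding $\Zp$-extension.

We have $\chi(U^C)=\Zp$, and $\chi(U^{C+1})\subset p\Zp$ since $U^{C+1}$ consists of $p$-th powers. Taking $p^j$-th powers gives $\chi(U^{C+je})=p^j\Zp$ and $\chi(U^{C+je+1})\subset p^{j+1}\Zp$. By local class field theory, $\Gamma^u=\Gamma$ for $u\leq C$, and $\Gamma^u$ has index $p^j$ for $C+(j-1)e<u\leq C+je$ and $j\geq 1$. It follows that $\psi_{K_\infty/K}(C+je)=Cp^j$, which gives \eqref{eq tower} and item $1$. Item $2$ follows from proposition \ref{prop norms}, since $\gamma\in\Gamma^u$ if and only if $\psi_{K_\infty/K}(u)\leq C$.
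\end{proof}

\section{$\varphi$-modules with non-commutative coefficients}

In this section, $E=k(\!(T)\!)$ with $k$ finite, and $v=v_E$. Tensor products are taken over $\Fp$.

\subsection{Filtered algebras and periods}\label{subsec filtered}

\begin{defi}
A filtered algebra is an associative unital $\Fp$-algebra $Q$ with two-sided ideals $Q=Q_0\supset Q_1\supset\cdots$ of finite codimension, such that $Q_iQ_j\subset Q_{i+j}$, $Q/Q_1=\Fp$ and $Q=\varprojlim Q/Q_m$. It has length at most $m$ if $Q_{m+1}=0$.
\end{defi}

The quotient of $Q$ by a closed two-sided ideal contained in $Q_1$ is a filtered algebra for the image filtration. Until the end of this section, $Q$ has length at most $m$, with $m\geq 1$, so that $Q$ is finite. We let $\varphi$ and $\G_E$ act on $Q\otimes E^\sep$ through the second factor, with $\varphi(q\otimes y)=q\otimes y^p$. The invariants of $\varphi$ are $Q$, and the invariants of $\G_E$ are $Q\otimes E$. Note that $1+Q_m\otimes E^\sep$ is a central subgroup of $1+Q_1\otimes E^\sep$.

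We choose a basis $(q_i)$ of $Q$ containing $1$, such that each $Q_j$ is spanned by a subset of it, and we let $\deg q_i$ be the largest $j$ such that $q_i\in Q_j$. If $Y=\sum q_i\otimes y_i$, we call $y_i$ a coordinate of $Y$ of degree $\deg q_i$. For $c\geq 0$, we set
$$w_c(Y)=\min_i\bigl(v(y_i)+c\deg q_i\bigr).$$
Thus $w_c(Y)\geq r$ if and only if $Y$ is a sum of elements $q\otimes y$ with $q\in Q_j$ and $v(y)\geq r-cj$. This shows that $w_c$ does not depend on the basis, and that
$$w_c(Y+Y')\geq\min(w_c(Y),w_c(Y')),\qquad w_c(YY')\geq w_c(Y)+w_c(Y').$$
If $Y\in 1+Q_1\otimes E^\sep$ and $w_c(Y)\geq 0$, then $w_c(Y^{-1})\geq 0$, because $Y^{-1}=\sum_{j\leq m}(1-Y)^j$.

\begin{defi}
Let $\rho:\G_E\to 1+Q_1$ be a continuous homomorphism. A period of $\rho$ is an element $U\in 1+Q_1\otimes E^\sep$ such that $g(U)=U\rho(g)$ for all $g\in\G_E$. The element $A=\varphi(U)U^{-1}$ then belongs to $1+Q_1\otimes E$, and we say that $A$ presents $\rho$.
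\end{defi}

\begin{lemm}\label{lemm periods}
\begin{enumerate}
\item Every $\rho$ has a period, and every period of $\rho\bmod Q_m$ lifts to a period of $\rho$.
\item If $U\in 1+Q_1\otimes E^\sep$ and $\varphi(U)U^{-1}\in Q\otimes E$, then $U$ is a period of $g\mapsto U^{-1}g(U)$.
\item If $A_1$ and $A_2$ present $\rho_1$ and $\rho_2$, and if $\varphi(X)A_1=A_2X$ for some $X\in 1+Q_1\otimes E$, then $\rho_1$ and $\rho_2$ are conjugate.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $U_0\in 1+Q_1\otimes E^\sep$ lift a period of $\rho\bmod Q_m$, and write $g(U_0)=(1+z_g)U_0\rho(g)$. Then $g\mapsto z_g$ is a continuous cocycle with values in $Q_m\otimes E^\sep$, so that $z_g=g(z)-z$ for some $z$, and $(1-z)U_0$ is a period of $\rho$. This gives item $1$ by induction on $m$. In item $2$, the element $U^{-1}g(U)$ is fixed by $\varphi$, so it lies in $1+Q_1$, and it is multiplicative in $g$. In item $3$, if $U_1$ and $U_2$ are the periods, then $Z=U_2^{-1}XU_1$ is fixed by $\varphi$. Hence $Z\in 1+Q_1$ and $Z=g(Z)=\rho_2(g)^{-1}Z\rho_1(g)$.
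\end{proof}

If $x\in Q_m\otimes E$, replacing $U$ by $(1+x)U$ replaces $A$ by $A+\varphi(x)-x$. By lemma \ref{lemm AS}, we can therefore always arrange, without changing $U\bmod Q_m$, that the coordinates of $A$ of degree $m$ are reduced.

\subsection{Poles and ramification}
The following proposition will be used once with $h=0$ and once with $c=0$. The idea of comparing a power of Frobenius with a nearby separable map is Abrashkin's.

\begin{prop}\label{prop poles to depth}
Let $c,h\geq 0$. If $A$ presents $\rho$, and if $w_c(A)\geq -h$ and $w_c(A^{-1})\geq -h$, then $\rho$ has depth at most $u_0=cm+\frac{2hp}{p-1}$.
\end{prop}
\begin{proof}
Assume that the largest break $u$ of $\rho$ is greater than $u_0$. If $q=p^\ell$ is a large enough power of the cardinality of $k$, there is an integer $a$ prime to $p$ such that $u_0<a/q$ and $b:=a/(q-1)<u$. Let $\iota:E\to E$ be the continuous $k$-algebra map such that $\iota(T)=T^q(1+T^a)$.

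The extension $E/\iota(E)$ is totally ramified of degree $q$, and it is separable since $d\iota(T)/dT\neq 0$. If $T(1+y)$ is a conjugate of $T$, then $v(y)\geq 0$ and
$$y^q+T^a\bigl((1+y)^{q+a}-1\bigr)=0.$$
If $y\neq 0$, this forces $v(y)>0$ and then $qv(y)=a+v(y)$, so that $v(y)=b$. By \eqref{eq herbrand}, we have $\psi_{E/\iota(E)}(x)=b+q(x-b)$ for $x\geq b$. Hence $\G_{\iota(E)}^u=\G_E^{u'}$, where $u'=b+q(u-b)>u$.

We extend $\iota$ to an automorphism of $E^\sep$, and we let $\rho_2(g)=\rho(\iota^{-1}g\iota)$ for $g\in\G_E$. Since $\iota^{-1}\G_{\iota(E)}^u\iota=\G_E^u$, the homomorphism $\rho_2$ is not trivial on $\G_E^{u'}$. If $U$ is the period which gives $A$, then $\iota(U)$ is a period of $\rho_2$ and $\varphi^\ell(U)$ is a period of $\rho$. Thus $A_2=\iota(A)$ presents $\rho_2$ and $A_1=\varphi^\ell(A)$ presents $\rho$. We now show that $\rho_2$ is conjugate to $\rho$, which contradicts $u'>u$.

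For $y\in E$, we have $v(\iota(y))=qv(y)$ and $v(\iota(y)-y^q)\geq qv(y)+a$. If $w=w_{qc}$, we get that $w(A_i^{\pm 1})\geq -qh$ and that $w(A_1-A_2)\geq a-qh$. For $X=1+Y$, the equation $\varphi(X)A_1=A_2X$ reads
$$Y=Y_0+\Phi(Y),\quad\text{where } Y_0=A_2^{-1}(A_1-A_2)\text{ and }\Phi(Y)=A_2^{-1}\varphi(Y)A_1.$$
The map $\Phi$ is additive. Since all coordinates have degree at most $m$, we have $w(\varphi(Y))\geq pw(Y)-(p-1)qcm$. Therefore, if $r=qcm+\frac{2qh}{p-1}$, then
$$w(\Phi(Y))-r\geq p\,(w(Y)-r).$$
Moreover $w(Y_0)-r\geq a-2qh-r=a-qu_0>0$. The series $\sum_{j\geq 0}\Phi^j(Y_0)$ thus converges in $Q_1\otimes E$ to a solution $Y$, and we conclude by lemma \ref{lemm periods}.
\end{proof}

When $h=0$, there is a converse.

\begin{prop}\label{prop depth to poles}
Let $c\geq 0$ and assume that $\rho$ has depth at most $cm$. Let $\overline{U}$ be a period of $\rho\bmod Q_m$ such that $w_c(\varphi(\overline{U})\overline{U}^{-1})\geq 0$. Then $\overline{U}$ lifts to a period $U$ of $\rho$ such that $w_c(\varphi(U)U^{-1})\geq 0$.
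\end{prop}
\begin{proof}
We lift $\overline{U}$ to a period $U$ and we write $\varphi(U)U^{-1}=A'+\alpha$, where $\alpha\in Q_m\otimes E$ is the part of degree $m$. We have $w_c(A')\geq 0$, and we may assume that the coordinates of $\alpha$ are reduced. Let $y\in Q_m\otimes E^\sep$ be such that $\varphi(y)-y=\alpha$, and let $U'=(1-y)U$. Then $\varphi(U')U'^{-1}=A'$, so that $A'$ presents the homomorphism
$$\rho'(g)=U'^{-1}g(U')=\rho(g)\bigl(1-(g(y)-y)\bigr).$$
By proposition \ref{prop poles to depth} with $h=0$, the depth of $\rho'$ is at most $cm$. The same is true for $\rho$, and therefore for $g\mapsto g(y)-y$. By lemma \ref{lemm AS}, the coordinates of $\alpha$ have valuation at least $-cm$, which means that $w_c(\alpha)\geq 0$.
\end{proof}

\section{Overconvergence over a $\Zp$-extension}

\subsection{Bounding the poles}\label{subsec poles}
In this subsection, $K$, $K_\infty$, $\Gamma$, $\gamma$, $E$ and $C$ are as in lemma \ref{lemm Zp}. Let $Q$ be a filtered algebra of length at most $m$, let $\rho:\G_K\to 1+Q_1$ be a continuous homomorphism, and let $U$ be a period of its restriction to $\G_E$. We let $A=\varphi(U)U^{-1}$, and for $g\in\G_K$ we let
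$$B_g=g(U)\rho(g)^{-1}U^{-1}.$$
Since $\G_E$ is normal in $\G_K$, the element $B_g$ is fixed by $\G_E$. Thus $B_g\in 1+Q_1\otimes E$. It depends continuously on $g$, and only through the image of $g$ in $\Gamma$. A direct computation gives
\begin{equation}\label{eq cocycle}
B_{gg'}=g(B_{g'})B_g,\qquad\varphi(B_g)A=g(A)B_g.
\end{equation}
We write $B=B_\gamma$. By \eqref{eq gain}, we have $w_C(\gamma(Y)-Y)\geq w_C(Y)+C$ for all $Y\in Q\otimes E$.

\begin{prop}\label{prop overconv Zp}
The period $U$ can be chosen so that $w_C(A)\geq 0$ and $w_C(\varphi(B)-1)\geq C$. We then also have $w_C(B-1)\geq C$.
\end{prop}
\begin{proof}
Let $y$ be a coordinate of $B-1$ of degree $j\geq 1$. If $v(y^p)\geq -C(j-1)$, then $v(y)\geq -C(j-1)$, which proves the last assertion.

We prove the first one by induction on $m$, the case $m=0$ being trivial. We lift a suitable period modulo $Q_m$ to a period $U$, and we write $A=A'+\alpha$ and $B=B'+\beta$, where $\alpha$ and $\beta$ are the parts of degree $m$. We may assume that the coordinates $\alpha_i$ of $\alpha$ are reduced. By induction, $w_C(A')\geq 0$, $w_C(\varphi(B')-1)\geq C$ and $w_C(B'-1)\geq C$. Since $Q_1Q_m=Q_mQ_1=0$, the second relation of \eqref{eq cocycle} gives
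$$\varphi(\beta)-\beta-(\gamma(\alpha)-\alpha)=(\gamma(A')-A')B'+A'(B'-1)-(\varphi(B')-1)A'.$$
The value of $w_C$ on the right hand side is at least $C$. For each coordinate of degree $m$, we therefore have
\begin{equation}\label{eq key}
v\bigl(\beta_i^p-\beta_i-(\gamma(\alpha_i)-\alpha_i)\bigr)\geq -C(m-1).
\end{equation}

Assume that $v(\alpha_i)<-Cm$. Then $v(\alpha_i)$ is prime to $p$, and by \eqref{eq gain} we get
$$v(\gamma(\alpha_i)-\alpha_i)=v(\alpha_i)+C<-C(m-1)\leq 0.$$
This integer is prime to $p$ because $p$ divides $C$, and by \eqref{eq key} it is equal to $v(\beta_i^p-\beta_i)$. This contradicts lemma \ref{lemm AS}. Hence $v(\alpha_i)\geq -Cm$. Now \eqref{eq key} gives $v(\beta_i^p-\beta_i)\geq -C(m-1)$, and thus $v(\beta_i^p)\geq -C(m-1)$. This shows that $w_C(\alpha)\geq 0$ and $w_C(\varphi(\beta))\geq C$.
\end{proof}

\subsection{A ramification bound over $K$}
Propositions \ref{prop overconv Zp} and \ref{prop poles to depth} bound the ramification of the restriction of $\rho$ to $\G_E$. We now descend this bound to $K$.

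\begin{theo}\label{theo depth}
Let $K$ be any $p$-adic field, with ramification index $e$, and let $Q$ be a filtered algebra of length at most $m$. Then every continuous homomorphism $\rho:\G_K\to 1+Q_1$ has depth at most $e\kappa(3m)$.
\end{theo}
\begin{proof}
A tamely ramified extension multiplies $e$ and the upper numbering by the same factor, so we may assume that we are in the situation of \S\ref{subsec poles}, with $m\geq 1$. We choose $U$ as in proposition \ref{prop overconv Zp}. Let $u>e\kappa(3m)$ and let $\sigma\in\G_K^u$. By \eqref{eq tower}, the number $x=\psi_{K_\infty/K}(u)$ satisfies
$$x>3em\geq\tfrac{p+1}{p-1}em=Cm+Cm/p.$$
Let $w=w_{C/p}$. We will show that
\begin{equation}\label{eq three}
w(U)\geq 0,\qquad w(\sigma(U)-U)>Cm/p,\qquad w(B_\sigma-1)>Cm/p.
\end{equation}

For the first inequality, we use the equation $\varphi(U)-U=(A-1)U$, and we prove by induction on $j$ that the coordinates $y$ of $U$ of degree $j$ satisfy $v(y)\geq -Cj/p$. Modulo $Q_{j+1}$, the product $(A-1)U$ only involves the coordinates of $U$ of degree less than $j$. Since $w_C(A-1)\geq 0$, the induction hypothesis gives $v(y^p-y)\geq -Cj$, and we conclude by lemma \ref{lemm AS}.

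For the second one, let $L$ be the compositum of $K_\infty$ and of the fixed field of $\ker\rho$, and let $M=X_K(L)$. Then $\G_M=\G_E\cap\ker\rho$, so the coordinates of $U$ lie in $M$. By proposition \ref{prop poles to depth}, the restriction of $\rho$ to $\G_E$ has depth at most $Cm$. The slope of $\psi_{M/E}$ on $]Cm,+\infty[$ is thus $e(M/E)$, and
$$\psi_{L/K}(u)=\psi_{M/E}(x)\geq e(M/E)\,(x-Cm).$$
By proposition \ref{prop norms} and \eqref{eq gain}, we get $v(\sigma(y)-y)\geq v(y)+x-Cm$ for all $y\in M$. Hence $w(\sigma(U)-U)\geq x-Cm>Cm/p$.

For the third one, lemma \ref{lemm Zp} shows that the image of $\sigma$ in $\Gamma$ lies in the closed subgroup generated by $\gamma^{p^j}$, where $Cp^j\geq x$, so that $p^j\geq m+1$. Let $\theta$ be the $\Fp$-linear operator $Y\mapsto\gamma(Y)B$ on $Q\otimes E$. By \eqref{eq cocycle}, we have $\theta^i(1)=B_{\gamma^i}$ for $i\geq 0$. Since
$$\theta(Y)-Y=(\gamma(Y)-Y)B+Y(B-1),$$
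the operator $\theta-1$ increases $w_C$ by at least $C$. Therefore $\theta^{p^j}-1=(\theta-1)^{p^j}$ increases it by at least $C(m+1)$, and so does $\theta^{p^ji}-1$ for every $i\geq 0$. By continuity, $w_C(B_\sigma-1)\geq C(m+1)$. A coordinate of $B_\sigma-1$ of degree $i\leq m$ then has valuation at least $C(m+1-i)>C(m-i)/p$, which finishes the proof of \eqref{eq three}.

Since $\sigma(U)=B_\sigma U\rho(\sigma)$, we have
$$\rho(\sigma)-1=U^{-1}B_\sigma^{-1}\bigl((\sigma(U)-U)-(B_\sigma-1)U\bigr),$$
so that $w(\rho(\sigma)-1)>Cm/p$ by \eqref{eq three}. But $w\leq Cm/p$ on the nonzero elements of $Q$, and thus $\rho(\sigma)=1$.
\end{proof}

\section{Overconvergence over the Kummer extension}

In this section, $K$ is any $p$-adic field, with ramification index $e$, residue field $k$ of degree $f$ over $\Fp$, and degree $n=ef$. We let $K_\infty/K$ be the Kummer extension of lemma \ref{lemm Kummer} and $E=k(\!(T)\!)$ be its field of norms. The filtered algebra $Q$ no longer has finite length, and $\rho:\G_K\to 1+Q_1$ is a continuous homomorphism.

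\begin{theo}\label{theo overconv Kummer}
There exist elements $a_j^+$ and $a_j^-$ of $Q\otimes k$, for $j\in\Z$, such that:
\begin{enumerate}
\item if $m\geq 1$ and $j>3e(m-1)$, then $a_j^+$ and $a_j^-$ belong to $Q_m\otimes k$;
\item for every $m\geq 1$, the image of $\sum_ja_j^+T^{-j}$ in $(Q/Q_{m+1})\otimes E$ presents the restriction to $\G_E$ of $\rho\bmod Q_{m+1}$, and its inverse is the image of $\sum_ja_j^-T^{-j}$.
\end{enumerate}
\end{theo}
\begin{proof}
By theorem \ref{theo depth}, the depth of $\rho\bmod Q_{m+1}$ is at most $e\kappa(3m)$. By proposition \ref{prop norms} and \eqref{eq tower}, the depth of its restriction to $\G_E$ is at most $3em$. Proposition \ref{prop depth to poles} with $c=3e$ now gives, by induction on $m$, compatible elements $A_m\in(Q/Q_{m+1})\otimes E$ which present these restrictions and satisfy $w_{3e}(A_m)\geq 0$. We also have $w_{3e}(A_m^{-1})\geq 0$. We let $a_j^\pm$ be the limit over $m$ of the coefficient of $T^{-j}$ in $A_m^{\pm 1}$. The two inequalities say that this coefficient has no coordinate of degree less than $j/3e$, which is item $1$.
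\end{proof}

\begin{proof}[Proof of theorem \ref{theo C}]
We fix a basis of $k$ over $\Fp$, so that an element of $Q_m\otimes k$ has $f$ components in $Q_m$. For $m>N$, we let $R_m\subset Q_m$ be the set of the components of the $a_j^+$ and $a_j^-$ with $3e(m-1)<j\leq 3em$. It has at most $2\cdot 3e\cdot f=6n$ elements.

Let $u=e\kappa(12N+1)$. The group $\Gal(K_\infty(\mu_{p^\infty})/K)$ is a closed subgroup of $\Zp\rtimes\Z_p^\times$, so each of its closed subgroups is topologically generated by $3$ elements. We choose $\sigma_1,\sigma_2,\sigma_3\in\G_K^u$ whose images generate the image of $\G_K^u$. Then $\G_K^u$ is topologically generated by the $\sigma_i$ and by the group
$$\G_K^u\cap\G_{K_\infty}=\G_E^{e(12N+1)}.$$
Let $R'$ be the set of the $\rho(\sigma_i)-1$. Since $u>e\kappa(12N)$, theorem \ref{theo depth} with $m=4N$ shows that $R'\subset Q_{4N+1}$.

Let $J$ be the closed two-sided ideal generated by $R'$ and the $R_m$. For every $m$, the restriction to $\G_E$ of $\rho\bmod(J+Q_{m+1})$ is presented by the image $A$ of $\sum_ja_j^+T^{-j}$. Since $a_j^\pm\in J\otimes k$ for $j>3eN$, we have $w_0(A^{\pm 1})\geq -3eN$. By proposition \ref{prop poles to depth} with $c=0$ and $h=3eN$, this restriction has depth at most $6eNp/(p-1)\leq 12eN$. As this bound does not depend on $m$, the homomorphism $\rho\bmod J$ is trivial on $\G_E^{e(12N+1)}$. It is also trivial on the $\sigma_i$, and therefore on $\G_K^u$.
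\end{proof}

\section{Infinite quotients of bounded depth}

\subsection{The Golod--Shafarevich inequality}
Let $\Lambda=\Fp\langle\!\langle X_1,\ldots,X_d\rangle\!\rangle$ be the algebra of non-commutative power series, and give $X_i$ an integer degree $d_i\geq 1$. Then $\Lambda$ is a filtered algebra, where $\Lambda_m$ consists of the series whose monomials all have degree at least $m$. For $r\in\Lambda$, we let $\deg r$ be the supremum of the $m$ such that $r\in\Lambda_m$. If $R\subset\Lambda_1$ and $0<t<1$, we set
$$P_R(t)=1-\sum_{i=1}^dt^{d_i}+\sum_{r\in R}t^{\deg r}.$$
The following is the inequality of Golod and Shafarevich \cite{GS64} in the form given by Vinberg \cite{Vin65} (see \cite{Ers12} for a survey). We recall its proof, since we need it for algebras and for infinitely many relations.

\begin{lemm}\label{lemm GS}
Let $Q=\Lambda/I$, where $I$ is the closed two-sided ideal generated by $R$, and let $b_m=\dim Q/Q_{m+1}$. If $P_R(t)\leq 0$, then $\sum_{m\geq 0}b_mt^m=+\infty$.
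\end{lemm}
\begin{proof}
We set $\Lambda_m=\Lambda$ and $b_m=0$ for $m<0$. Let $m\geq 0$. Since $\Lambda_1=\bigoplus_i\Lambda X_i$, the space $\Lambda_1/(I\Lambda_1+\Lambda_{m+1})$ has dimension $\sum_ib_{m-d_i}$. It surjects onto $Q_1/Q_{m+1}$, and the kernel is spanned by the images of the $\Lambda r$ for $r\in R$. The image of $\lambda r$ is zero if $\lambda\in I+\Lambda_{m+1-\deg r}$. Therefore
$$b_m-1\geq\sum_ib_{m-d_i}-\sum_{r\in R}b_{m-\deg r}.$$
If $b(t)=\sum b_mt^m$ were finite, summing over $m$ would give $P_R(t)b(t)\geq 1/(1-t)>0$.
\end{proof}

Recall from \cite[Ch. 7]{Koc02} that $x_i\mapsto 1+X_i$ identifies the completed group algebra of the free pro-$p$ group on $x_1,\ldots,x_d$ with $\Lambda$. If $G$ has the pro-$p$ presentation $\langle x_1,\ldots,x_d\mid\mathcal{R}\rangle$, then $\Fp[\![G]\!]$ is the quotient of $\Lambda$ by the closed ideal generated by $R=\{r-1:r\in\mathcal{R}\}$.

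\begin{defi}\label{defi GS}
A pro-$p$ group $G$ is Golod--Shafarevich if there exist such a presentation, degrees $d_i$, and $t\in\,]0,1[$ such that $P_R(t)<0$.
\end{defi}

Let $d(G)$ and $r(G)$ be the minimal numbers of generators and of relations of $G$. If we take a minimal presentation and all the $d_i$ equal to $1$, then $R\subset\Lambda_2$, so that
\begin{equation}\label{eq minimal}
P_R(t)\leq 1-d(G)t+r(G)t^2.
\end{equation}

\begin{theo}\label{theo quotient}
Let $G$ be a Golod--Shafarevich group, with $R$ and $t$ as in definition \ref{defi GS}. For $1\leq i\leq g$, let $K_i$ be a $p$-adic field of degree $n_i$ and ramification index $e_i$, and let $\rho_i:\G_{K_i}\to G$ be a continuous homomorphism. Let $N\geq 1$ be an integer such that
\begin{equation}\label{eq N}
P_R(t)+\sum_{i=1}^g\Bigl(\frac{6n_it^{N+1}}{1-t}+3t^{4N+1}\Bigr)\leq 0,
\end{equation}
which is the case for $N$ large enough. Then $G$ has a quotient $G'$ which is infinite and is not $p$-adic analytic, and in which the image of $\G_{K_i}^{e_i\kappa(12N+1)}$ is trivial for all $i$.
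\end{theo}
\begin{proof}
Let $Q=\Fp[\![G]\!]$, with the filtration coming from $\Lambda$, so that $G\subset 1+Q_1$. We apply theorem \ref{theo C} to each $\rho_i$, and we let $Q'$ be the quotient of $Q$ by the closed ideal generated by all the elements obtained in this way. Let $G'$ be the image of $G$ in $1+Q'_1$. By construction, the given ramification groups have trivial image in $G'$.

Every element of $Q_m$ lifts to $\Lambda_m$. Hence $Q'$ is the quotient of $\Lambda$ by a set of relations $R''$ such that $P_{R''}(t)$ is at most the left hand side of \eqref{eq N}. By lemma \ref{lemm GS}, the dimension of $Q'/Q'_m$ is not bounded by a polynomial in $m$. If $\mathfrak{a}$ is the augmentation ideal of $\Fp[\![G']\!]$, then $\Fp[\![G']\!]/\mathfrak{a}^m$ surjects onto $Q'/Q'_m$. By a theorem of Lazard \cite[Appendice A3]{Laz65}, the dimension of $\Fp[\![G']\!]/\mathfrak{a}^m$ is bounded by a polynomial in $m$ if $G'$ is $p$-adic analytic. Thus $G'$ is not $p$-adic analytic, and in particular it is infinite.
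\end{proof}

\subsection{Arithmetically profinite extensions}

\begin{proof}[Proof of theorem \ref{theo A}]
Let $H=\Gal(L/K')$ be an open subgroup of $G$ which has a Golod--Shafarevich quotient. By theorem \ref{theo quotient}, there exist a quotient $H'$ of $H$ which is not $p$-adic analytic, and a real number $u'$ such that $\G_{K'}^{u'}$ has trivial image in $H'$. By \eqref{eq subgroup}, we have $\G_K^u\subset\G_{K'}^{u'}$ for $u$ large enough. The open subgroup $H/G^u$ of $G/G^u$ then surjects onto $H'$, so that $G/G^u$ is infinite and is not $p$-adic analytic.

A free pro-$p$ group of rank at least $2$ surjects onto the free pro-$p$ group of rank $2$, for which $P_\emptyset(t)=1-2t$ is negative when $t>1/2$. On the other hand, a totally ramified $\Zp$-extension is APF. This proves the last assertion.
\end{proof}

\subsection{Number fields}
We use the notations of the introduction. The set $S$ contains no infinite place, so the real places of $F$ split completely in $F_S$. We let $F_{S,\nu}\subset F_S$ be the extension of $F$ with group $G_{S,\nu}$.

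\begin{prop}\label{prop known}
\begin{enumerate}
\item If $S$ is not empty, then $G_S$ is finitely presented and
$$d(G_S)-r(G_S)\geq\delta_S-(r_1+r_2)+1.$$
\item Every open subgroup of $G_{S,\nu}$ has finite abelianization.
\item If $M/F$ is a finite subextension of $F_{S,\nu}$, then
$$\rd_M\leq\rd_F\prod_{\p\in S}(\mathrm{N}\p)^{(\nu_\p+1)/[F:\Q]}.$$
\end{enumerate}
\end{prop}
\begin{proof}
Item $1$ is due to Shafarevich, see \cite[Thm. 11.5 and Thm. 11.8]{Koc02}. Items $2$ and $3$ are \cite[Thm. 3.5]{HM02} and \cite[Thm. 4.2]{HM02}.
\end{proof}

\begin{proof}[Proof of theorem \ref{theo B}]
Let $H=\Gal(F_S/F')$ be an open subgroup of $G_S$ which has a Golod--Shafarevich quotient. We apply theorem \ref{theo quotient} to this quotient and to the completions of $F'$ at its primes above $p$. We get a quotient $H'$ of $H$ which is not $p$-adic analytic, and in which the ramification groups of large index at these primes are trivial. At the primes which do not divide $p$, the ramification groups of positive index are trivial in any pro-$p$ extension. By \eqref{eq subgroup}, if $\nu$ is large enough, the ramification group of index $\nu_\p$ of every prime of $F_S$ above every $\p\in S$ is contained in the kernel of $H\to H'$. These groups generate the kernel of $G_S\to G_{S,\nu}$. Hence an open subgroup of $G_{S,\nu}$ surjects onto $H'$, which proves item $1$.

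If $\delta_S>r_1+r_2$, then $1-d(G_S)+r(G_S)<0$ by proposition \ref{prop known}. Taking $t$ close to $1$ in \eqref{eq minimal} shows that $G_S$ is Golod--Shafarevich, and item $2$ follows from item $1$.

Assume now that $\delta_S=r_1+r_2$. An open subgroup $H=\Gal(F_S/F')$ is the group of the maximal pro-$p$ extension of $F'$ unramified outside the primes above $S$. Passing from $F$ to $F'$ multiplies both $\delta_S$ and $r_1+r_2$ by $[F':F]$, so that $r(H)\leq d(H)-1$. Suppose that $d=d(H)\geq 3$ for some $H$. Then
$$1-dt+r(H)t^2\leq(1-t)(1-(d-1)t)<0\quad\text{for } 1/(d-1)<t<1,$$
so $H$ is Golod--Shafarevich. By item $1$, the group $G_{S,\nu}$ is infinite for $\nu$ large enough, and $G_S$ is not $p$-adic analytic.

Otherwise, every open subgroup of $G_S$ is generated by two elements. Then $G_S$ is $p$-adic analytic, of dimension at most $2$ \cite[Ch. 8]{DDMS99}, so it has a solvable open subgroup. The same is true of $G_{S,\nu}$. Since its open subgroups have finite abelianization, $G_{S,\nu}$ is finite for all $\nu$. This proves item $3$.
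\end{proof}

\section{Explicit computations}

In this section, $F$ is a totally imaginary number field of degree $n$, and $S$ is the set of its primes above $p$.

\subsection{A uniform bound for the root discriminant}

\begin{proof}[Proof of theorem \ref{theo D}]
Let $d=d(G_S)$. By proposition \ref{prop known}, we have $0\leq r(G_S)\leq d-1-n/2$. We take a minimal presentation of $G_S$ and $t=3/5$. By \eqref{eq minimal}, and since $n\geq 2$, we get
$$P_R(t)\leq 1-dt+(d-1-n/2)t^2\leq 1-(1+n/2)t=\frac{2}{5}-\frac{3n}{10}\leq-\frac{n}{10}.$$
We apply theorem \ref{theo quotient} to the completions $F_\p$ for $\p\in S$, with $N=9$. There are at most $n$ of them and their degrees add up to $n$. The sum in \eqref{eq N} is therefore at most $n(15t^{10}+3t^{37})<0.091\,n$, so that \eqref{eq N} holds.

It follows that $G_{S,\nu}$ is infinite for $\nu_\p=e_\p\kappa(109)$, where $e_\p$ is the ramification index of $F_\p$. Let $f_\p$ be its residue degree. By proposition \ref{prop known}, every finite subextension $M$ of $F_{S,\nu}$ satisfies
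\begin{equation}\label{eq rd}
\rd_M\leq\rd_F\cdot p^{\,\kappa(109)+\frac{1}{n}\sum_\p f_\p}\leq\rd_F\cdot p^{\,\kappa(109)+1},
\end{equation}
and $\kappa(109)\leq 1+109/p$ by the definition of $\kappa$.

Let now $F=\Q(i)$ and $p=2$. The field $F_{S,\nu}$ is Galois over $\Q$ by maximality, so it is an infinite pro-$2$ extension of $\Q$, unramified outside $\{2,\infty\}$. We have $\rd_F=2$ and $\kappa(109)=6+109/64$, and the first inequality of \eqref{eq rd} gives $\rd_M\leq 2^{3/2+\kappa(109)}<590$. The bound also holds for the subfields which do not contain $i$, since the root discriminant does not decrease in an extension.
\end{proof}

\begin{rema}
The inequality \eqref{eq N} is strict in this proof, which leaves room for more relations. By the Chebotarev density theorem, there are distinct primes $\mathfrak{l}_1,\mathfrak{l}_2,\ldots$ outside $S$ whose Frobenius elements lie in $1+Q_{m_1},1+Q_{m_2},\ldots$, with $\sum_jt^{m_j}$ as small as we wish. Adding the relations $\mathrm{Frob}_{\mathfrak{l}_j}-1$, as in \cite{HMR21}, shows that in the first assertion of theorem \ref{theo D} we may also require that infinitely many primes of $F$ split completely.
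\end{rema}

\subsection{A lower bound}
For a fixed imaginary quadratic field $F$, the following proposition applies to infinitely many $p$. The ratio between the factor $p^{2+109/p}$ of theorem \ref{theo D} and the factor below is $p^{111/p}$, which tends to $1$.

\begin{prop}\label{prop lower bound}
Let $F$ be an imaginary quadratic field, and let $p$ be a prime which is inert in $F$ and does not divide its class number. If $M/F$ is a nontrivial finite Galois $p$-extension unramified outside $p$, then $\rd_M\geq p^{2-2/p}\cdot\rd_F$.
\end{prop}
\begin{proof}
The field $M$ contains a cyclic extension $M_1/F$ of degree $p$. It is ramified because $p$ does not divide the class number, so it is wildly ramified at $p$ and its conductor is divisible by $p^2$. The relative discriminant of $M_1/F$ is then divisible by $p^{2(p-1)}$, and its norm by $p^{4(p-1)}$. Since $[M_1:\Q]=2p$, we get $\rd_M\geq\rd_{M_1}\geq p^{2-2/p}\cdot\rd_F$.
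\end{proof}

\end{document}
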